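\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}
\title{Quasicrystalline measures of maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every $d\geq 4$ we construct a nearest neighbor $\zz^d$ shift of finite type with a safe symbol whose measure of maximal entropy is unique and factors onto an infinite odometer. It comes from a translation-invariant nearest neighbor interaction, with finitely many spins and finite energies, which has no periodic pure phase at any sufficiently low positive temperature: its only equilibrium state is a mixture of small perturbations of aperiodic tilings. No parameter needs to be tuned. The main new tool is an aperiodic set of Wang tiles for which the frequency of every $\ell\times\ell$ pattern changes by at most $O(\ell^2\epsilon)$ when the matching rules are violated with density $\epsilon$.
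\end{abstract}
\maketitle

\section{Introduction}\label{intro}

A mixing one-dimensional shift of finite type (SFT) has exactly one measure of maximal entropy, and that measure is isomorphic to a Bernoulli measure. In higher dimensions the same conclusions hold when the constraints are weak. Pavlov \cite{P} proved both for nearest neighbor $\zz^d$ SFTs whose entropy is close to the logarithm of the alphabet size. Earlier uniqueness criteria \cite{MP, BS1} ask that most letters be safe symbols, meaning letters which may be placed next to anything.

At the other extreme are the aperiodic SFTs of Berger \cite{Be}, in which the constraints force a non-periodic hierarchy on every point. A single safe symbol destroys all such rigidity, since any part of a point can then be erased and replaced. Long-range order can still appear in a measure of maximal entropy, but only for statistical reasons. In the standard examples this order is periodic: the iceberg model of \cite{BS0} chooses a sign, and the hard-core model chooses a sublattice. It is natural to ask whether maximizing entropy can, by itself, force order which is not periodic.

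Through the correspondence between SFTs and finite range interactions \cite{H}, this is a form of an old problem in statistical physics (see \cite{R, M1, EMZ}). Aperiodic tiles give finite range interactions without periodic ground states. Is there a finite range interaction, with finitely many spins and no hard constraints, without periodic pure phases at a positive temperature? One difficulty is that thermal fluctuations give each local pattern a small free energy of its own. A sparse array of defects may then pay for itself by changing the frequencies of patterns, and so lock the system into a periodic approximation of the tiling.

We show that the answer to both questions is yes in every dimension $d\geq4$. Our model has a unique translation-invariant Gibbs measure at all low temperatures, and this measure is a quasicrystal: it has the odometer $\zz_2^2$ as a factor. To our knowledge, earlier constructions either used interactions of infinite range or produced non-periodic phases without excluding periodic ones.

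The proof has two parts. First we build an aperiodic set of Wang tiles in which all supertiles of a given level contain \emph{exactly} the same number of copies of each sufficiently smaller pattern. Each defect can then change the count of a given pattern by only a bounded amount. Next we place these tiles along two coordinates of $\zz^d$ and couple them ferromagnetically along the others. We show that the free energy of any equilibrium state is the average of a quasilocal function of an underlying two-dimensional array of tiles. By the first part, the thermal contribution to this function cannot pay for any defects.

Section~\ref{defns} contains definitions and the known results that we use. In Section~\ref{results} we state our theorems and derive the one about SFTs. The tile set is constructed in Section~\ref{tiles}, and the equilibrium states are determined in Section~\ref{states}. Section~\ref{comparison} compares our results with earlier work, and Section~\ref{dimension} discusses the smallest possible dimension.

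\section{Definitions and preliminaries}\label{defns}

We write $\vec e_i$ for the standard basis vectors, $\sigma_v$ for the shift by $v$, and $B_n=[-n,n]^d$. Distances are $\ell_\infty$ distances, and paths are nearest neighbor paths. The restriction of $x$ to $W$ is $x_W$, and the integral of $f$ against $\mu$ is $\mu(f)$. The group of $2$-adic integers is $\zz_2$.

\begin{definition}
A \textbf{nearest neighbor $\zz^d$ SFT} is the set of points of $A^{\zz^d}$, for a finite alphabet $A$, which avoid a given list of pairs of adjacent letters. A letter which occurs in none of these pairs is a \textbf{safe symbol}. A \textbf{measure of maximal entropy} is a shift-invariant probability measure $\mu$ on the SFT which maximizes the entropy $h(\mu)$.
\end{definition}

An SFT with a safe symbol is strongly irreducible and has dense periodic points.

\begin{definition}
A \textbf{tile set} is a finite set $T$ whose elements have colors assigned to their four sides. A \textbf{mismatch} in an array of tiles is a pair of adjacent tiles with different colors on their common side. An array without mismatches is \textbf{valid}, and a valid array on $\zz^2$ is a \textbf{tiling}. For a shift-invariant probability measure $\nu$ on $T^{\zz^2}$, the \textbf{defect density} $\epsilon(\nu)$ is the expected number of mismatches among the two pairs $\{0,\vec e_1\}$ and $\{0,\vec e_2\}$.
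\end{definition}

\begin{definition}
An \textbf{interaction} on a finite set $S$ of spins is a family $\Phi$ of functions $\Phi_i:S\times S\to\mathbb R$, $1\le i\le d$. It gives the edge $\{v,v+\vec e_i\}$ the energy $\Phi_i(x_v,x_{v+\vec e_i})$. We put
\[
e(x)=\sum_{i=1}^d\Phi_i(x_0,x_{\vec e_i}).
\]
A probability measure on $S^{\zz^d}$ is \textbf{Gibbs on} a finite set $\Lambda$, at inverse temperature $\beta$, if the conditional law of $x_\Lambda$ given $x_{\Lambda^c}$ is proportional to $\exp(-\beta E)$, where $E$ is the total energy of the edges meeting $\Lambda$. It is a \textbf{Gibbs measure} if this holds for every finite $\Lambda$. A Gibbs measure is \textbf{extremal} (a pure phase) if it is trivial on tail events, and \textbf{periodic} if it is invariant under a finite index subgroup of $\zz^d$.
\end{definition}

\begin{proposition}[Variational principle, {\cite[Chapter 15]{G}}]\label{VP}
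Shift-invariant Gibbs measures exist, and they are exactly the shift-invariant probability measures maximizing $h(\mu)-\beta\mu(e)$.
\end{proposition}

These measures are called \textbf{equilibrium states}, and the maximum is denoted by $p$. We next recall the chessboard estimate for reflections through planes of sites.

\begin{proposition}[\cite{FILS}; see also {\cite[Section 5]{Bi}}]\label{chess}
Let $L$ be even, let $\Sigma$ be finite, and let $\PP$ be the probability measure on $\Sigma^{(\zz/L\zz)^k}$ proportional to $\prod_z a(x_z)\prod_{z\sim z'}w(x_z,x_{z'})$, where $a,w>0$ and $w$ is symmetric. For each of the $L^k$ unit cubes $Q=z+\{0,1\}^k$, let $\mathcal A_Q\subseteq\Sigma^{\{0,1\}^k}$ be invariant under the reflections of the cube. Then
\[
\PP(x_Q\in\mathcal A_Q\text{ for all }Q)\le\prod_Q\PP(x_{Q'}\in\mathcal A_Q\text{ for all }Q')^{1/L^k}.
\]
\end{proposition}

We denote total variation distance by $\|q-q'\|=\max_E|q(E)-q'(E)|$. The following lemma is due to van den Berg \cite{vdB}.

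\begin{lemma}\label{disagree}
Let $V\subseteq\Lambda$ be finite, and let $x,x'$ be independent, with laws which are Gibbs on $\Lambda$. The distance between the laws of $x_V$ and $x'_V$ is at most the probability that $V$ is joined to $\Lambda^c$ by a path of sites at which $x$ and $x'$ differ.
\end{lemma}

\begin{proof}
When there is no such path, exchange $x$ and $x'$ on those components of the set of disagreements which meet $V$. This involution preserves the sum of the two energies, and hence the joint law. It also exchanges $x_V$ and $x'_V$.
\end{proof}

Finally we record three elementary facts about laws $q,q'$ on finite sets. The letter $H$ denotes Shannon entropy, and in (F2) and (F3) the laws have full support.
\begin{itemize}
\item[(F1)] For laws on $S$, $|H(q)-H(q')|\le C\|q-q'\|^{1/2}$, where $C$ depends only on $|S|$.
\item[(F2)] For laws of a pair $(X,Y)$, $\EE_q\|q(X\in\cdot\,|Y)-q'(X\in\cdot\,|Y)\|\le2\|q-q'\|$. If $X$ takes values in $S$, it follows that $|H_q(X|Y)-H_{q'}(X|Y)|\le C\|q-q'\|^{1/2}$, again with $C$ depending only on $|S|$.
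\item[(F3)] For laws of $(X_1,\dots,X_m)$,
\[
\|q-q'\|\le\sum_j\EE_q\|q(X_j\in\cdot\,|X_1,\dots,X_{j-1})-q'(X_j\in\cdot\,|X_1,\dots,X_{j-1})\|.
\]
\end{itemize}

\section{Main results}\label{results}

We begin with the tile set.

\begin{theorem}\label{tilethm}
There are a tile set $T$ and a constant $C_0\ge1$ with the following properties.

{\rm (A)} The space $Y$ of tilings is nonempty and carries a unique shift-invariant probability measure $\nu_0$. There is a continuous map $\vartheta:Y\to\zz_2^2$ with $\vartheta(\sigma_b\tau)=\vartheta(\tau)+b$ for all $b\in\zz^2$.

{\rm (B)} If $\nu$ is a shift-invariant probability measure on $T^{\zz^2}$ and $f$ depends only on an $\ell\times\ell$ square, then
\[
|\nu(f)-\nu_0(f)|\le C_0\,\ell^2\,\|f\|_\infty\,\epsilon(\nu).
\]

{\rm (C)} If $C_0\ell^2\epsilon(\nu)<1$, then every $\ell\times\ell$ pattern of positive $\nu_0$-measure has positive $\nu$-measure.
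\end{theorem}

Fix this $T$ and a dimension $d\ge4$. We write sites as $v=(b,z)\in\zz^2\times\zz^{d-2}$, and call $\{b\}\times\zz^{d-2}$ the \textbf{fiber} over $b$. Put $J=4^d$ and $\delta=1/(8dC_0)$.

\begin{definition}
An interaction on a finite set $S\supseteq T$ is \textbf{admissible} if the following hold.

(i) For $i=1,2$ we have $|\Phi_i|\le2$. For $t,t'\in T$, we have $|\Phi_i(t,t')|\le\delta$ if $t'$ matches $t$ in direction $\vec e_i$, and $\Phi_i(t,t')\ge1$ if it does not.

(ii) For $i\ge3$, all $\Phi_i$ equal one symmetric function $\Psi$. We have $|\Psi(t,t)|\le\delta$ for $t\in T$, and $\Psi\ge J$ on all other pairs.
\end{definition}

The simplest example has $S=T$, and charges $1$ for each mismatch and $J$ for each pair of unequal neighbors in a fiber.

\begin{theorem}\label{mainresult}
For every $d\ge4$, every admissible interaction and all sufficiently large $\beta$, the following hold.

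{\rm (A)} There is a unique shift-invariant Gibbs measure $\mu$.

{\rm (B)} We have $\mu=\int\lambda_\tau\,d\nu_0(\tau)$, where $\lambda_\tau$ is an extremal Gibbs measure satisfying $\lambda_\tau(x_{(b,z)}\ne\tau_b)\le Ce^{-\beta/4}$ at every site, with $C$ independent of $\beta$.

{\rm (C)} The measure $\mu$ factors onto the odometer $\zz_2^2$, on which $(b,z)$ acts by adding $b$.

{\rm (D)} No extremal Gibbs measure is periodic.
\end{theorem}

\begin{theorem}\label{mainsft}
For every $d\ge4$ there is a nearest neighbor $\zz^d$ SFT with a safe symbol which has a unique measure of maximal entropy, and for which this measure factors onto the odometer $\zz_2^2$. In particular, no ergodic component of this measure for a finite index subgroup of $\zz^d$ is weakly mixing.
\end{theorem}

\begin{proof}[Proof, assuming Theorem~\ref{mainresult}]
We encode weights by multiplicities of letters, in the spirit of \cite{BS0,H}. Let $S=T\cup\{*\}$. For $i=1,2$, let $\Phi_i$ be $1$ on mismatched pairs of tiles and $0$ on all other pairs. Let $\Psi$ be $0$ on equal tiles and $J$ on unequal tiles. With $J'=Jd/(d-2)$, put $\Psi(t,*)=\Psi(*,t)=J'$ and $\Psi(*,*)=2J'$. This interaction is admissible. Take a large $\beta$ for which $e^\beta$ is an integer, and let $M=e^{\beta J}$.

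The alphabet of our SFT is $\{*\}\cup(T\times(\zz/M\zz)^{2d})$. Thus a site carries either $*$, or a tile together with one label for each incident edge. The letter $*$ is safe. Letters with tiles $t,t'$ may be adjacent in direction $\vec e_i$ if the sum mod $M$ of their labels on the common edge lies in $\{0,\dots,Me^{-\beta\Phi_i(t,t')}-1\}$.

Given the spins, the labels on different edges do not constrain each other. An edge has $M^2e^{-\beta\Phi_i(t,t')}$ labelings if it joins two tiles, $M$ if it has one endpoint $*$, and one if it has two. Every shift-invariant $\mu$ on $S^{\zz^d}$ therefore has a \emph{uniform lift}, in which the edges are labeled independently and uniformly given the spins. The entropy of this lift is
\[
h(\mu)+2d\log M-\beta\mu(e),
\]
because each $*$ loses $2d\log M=2(d-2)\beta J'$. A measure of maximal entropy has uniform conditional distributions on finite sets \cite[Proposition 1.20]{BS1}, so it is the uniform lift of its spin marginal. By Proposition~\ref{VP}, the measures of maximal entropy are exactly the uniform lifts of the equilibrium states. Parts (A) and (C) of Theorem~\ref{mainresult} now give the first assertion. The second holds because every ergodic component for a finite index subgroup still factors onto an infinite odometer.
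\end{proof}

\section{A balanced aperiodic tile set}\label{tiles}

In this section we prove Theorem~\ref{tilethm}. We use the fixed point method of Durand, Romashchenko and Shen \cite[Section 2]{DRS}, in which a large block of tiles simulates a single tile. The new ingredient is a system of masks which makes pattern counts independent of the simulated tile. It resembles the dual-rail logic used to make the power consumption of a circuit independent of its data.

\subsection*{Schemes}
Let $G=(\zz/2\zz)^4$, let $n$ be a large power of $2$, and divide $[0,n]^2$ into $n^2$ unit \textbf{cells}. Suppose that a bit is written on each side of each cell. We list the four bits of a cell as a vector $y\in G$, in the following order: the vertical side with even abscissa, the vertical side with odd abscissa, the horizontal side with even ordinate, the horizontal side with odd ordinate. A side shared by two cells then occupies the same coordinate of both vectors.

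\begin{definition}
A \textbf{scheme} $R$ assigns a set $R_c\subseteq G$ to each cell $c$. A \textbf{filling} of $R$ is a choice of bits for which the vector of each cell $c$ lies in $R_c$.
\end{definition}

By choosing $R_c$ we can make a cell blank ($R_c=\{0\}$), a piece of wire, a fork, a crossing of two wires, a Boolean gate, or a test that a bit has a given value. Unused sides are always forced to be $0$. Thus any Boolean circuit can be drawn as part of a scheme.

We now turn a scheme into a tile set $T(R)$. Put $N=16n$. Let $u_0,\dots,u_{15}$ enumerate $G$, and extend this sequence with period $16$. We regard a \textbf{position} $(i,j)\in\{0,\dots,N-1\}^2$ as lying in the cell $c=(\lfloor i/16\rfloor,\lfloor j/16\rfloor)$, and call it \textbf{flagged} if $u_i+u_j\notin R_c$. Define
\[
T(R)=\{(i,j,s)\ :\ s\in G,\text{ and }s\ne0\text{ if }(i,j)\text{ is flagged}\}.
\]
For $a\in\zz/N\zz$, let $\pi_a:G\to G$ be the identity if $16\nmid a$. If $16\mid a$, let $\pi_a$ set to zero all coordinates except the first (when $a/16$ is even) or the second (when $a/16$ is odd). Define $\pi'_a$ in the same way, using the third and fourth coordinates. The colors of the tile $(i,j,s)$ are
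\[
\begin{array}{ll}
\text{west: }(i,j,\pi_i(s+u_i)),&\text{east: }(i+1,j,\pi_{i+1}(s+u_i)),\\[2pt]
\text{south: }(i,j,\pi'_j(s+u_j)),&\text{north: }(i,j+1,\pi'_{j+1}(s+u_j)),
\end{array}
\]
with positions read mod $N$.

A \textbf{macro-tile} is a valid $N\times N$ array whose lower left tile has position $(0,0)$. Attach to each tile the vector $y=s+u_i+u_j$. The matching rules say that positions are consecutive, that $y$ is constant on each $16\times16$ cell, and that adjacent cells agree in the coordinate belonging to their common side. Moreover $s=0$ exactly when $y=u_i+u_j$, and $u_i+u_j$ takes every value in each cell. So the flags say exactly that $y\in R_c$. Therefore macro-tiles correspond bijectively to fillings of $R$, and two macro-tiles match if and only if their fillings agree along the common side.

\begin{definition}
The four \textbf{views} of a tile $(i,j,s)$ are
\[
(i,j),\qquad(i,s),\qquad(j,s),\qquad\big(\mathbf 1[(i,j)\text{ is flagged}],\ \mathbf 1[s=0]\big).
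\]
\end{definition}

\begin{lemma}\label{views}
If $g:T(R)\to\mathbb R$ is a function of one view, then the sum of $g$ over a macro-tile is the same for all macro-tiles.
\end{lemma}

\begin{proof}
Each position occurs once. In each row and each column of a cell, $s=y+u_i+u_j$ takes every value once, so each value of $(i,s)$ and each value of $(j,s)$ occurs $n$ times. It also follows that exactly $16n^2$ tiles have $s=0$. None of these is flagged, and the number of flagged positions is fixed. This determines the counts for the last view.
\end{proof}

\begin{lemma}\label{scheme}
For all large $n$ there are a scheme $R$ and a bijection from $T(R)$ to the set of fillings of $R$ with the following properties.

{\rm (i)} The bits on each side of the filling of $t$ encode the corresponding color of $t$, by an injective code which is the same for opposite sides.

{\rm (ii)} The corner cells are blank. Every other cell on the border is blank or is a straight wire perpendicular to the border.

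{\rm (iii)} For each cell, its vector in the filling of $t$ is a function of one view of $t$.
\end{lemma}

\begin{proof}
On each side we reserve $2\log_2N+4$ ports, at the same places on opposite sides. They carry the three entries of a color in binary. We call the last four the data ports and the others the position ports. There are also four branching wires which are attached to no port. They may carry any bits, and we call the vector of these bits $s$. The scheme contains the following circuits.
\begin{enumerate}
\item A \emph{position circuit} reads the position ports of all four sides. It tests that they are those of a tile with some position $(i,j)$, and outputs one bit saying whether $(i,j)$ is flagged.
\item A \emph{west circuit} is attached directly to the west data ports. It also reads $s$ and $i$ mod $32$, and tests that these ports carry $\pi_i(s+u_i)$. The east circuit is analogous. So are the south and north circuits, which read $s$ and $j$ mod $32$. The residues of $i$ and $j$ are taken from the west position ports.
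\item A \emph{zero circuit}, placed beside the output of the position circuit, reads $s$ and outputs $\mathbf 1[s=0]$. The two outputs enter one cell, which forbids them from both being $1$.
\end{enumerate}
The short wires at the data ports and at the two outputs cross nothing. The other $O(\log n)$ wires are routed around the circuits, each using a bounded number of straight segments, so that a cell contains at most two of them. All remaining cells are blank.

The position circuit has to compute the flags of the scheme which contains it. This self-reference is resolved as in \cite[Section 2.3]{DRS}. We take the position circuit to be the space-time diagram of $\lfloor\sqrt n\rfloor$ steps of a universal Turing machine, drawn as a periodic array of one fixed circuit, with a program $\mathsf p$ written into its first row. The set $R_c$ can then be computed from $(\mathsf p,n,c)$ in time polynomial in $|\mathsf p|+\log n$. By Kleene's recursion theorem there is one program $\mathsf p$ which reads $n$ from the length of its input and uses its own text to perform task (1), in time polynomial in $\log n$. For large $n$ this computation fits in the diagram, and all circuits and wires fit in $[0,n]^2$.

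In a filling, the position ports and the four free wires determine a tile $(i,j,s)\in T(R)$, and this tile determines every other bit. Conversely, every tile gives a filling. This is the required bijection, and (i) and (ii) hold by construction.

It remains to check (iii). The bits of the position circuit and its output are functions of $(i,j)$. The bits of the west and east circuits and their data ports are functions of $(i,s)$, and those on the south and north are functions of $(j,s)$. The bits of the zero circuit and its output are functions of $s$, and the cell joining the two outputs depends on the fourth view. Every other wire carries a function of just one of $i$, $j$ and $s$. A cell containing one or two such wires therefore depends on one of the first three views.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tilethm}]
Fix a scheme as in Lemma~\ref{scheme} and let $T=T(R)$. Let $\zeta(t)$ be the macro-tile corresponding to the filling of $t$. Then $\zeta$ is a bijection from tiles to macro-tiles, and two tiles match if and only if their images do. We regard $\zeta$ as a substitution. The arrays $\zeta^k(t)$ are valid, so $Y\neq\varnothing$ by compactness.

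In a valid rectangle the positions determine a grid of $N\times N$ blocks. The blocks contained in the rectangle are macro-tiles, and their preimages under $\zeta$ form a valid rectangle. By iterating this we obtain grids of mesh $N^2,N^3,\dots$, for as long as the rectangle contains a complete block. For a tiling $\tau$, let $\vartheta(\tau)$ record the location of the origin in all these grids. Since $N$ is a power of $2$, this is a continuous equivariant map to $\zz_2^2$.

Let $f$ depend only on $[0,\ell)^2$. Take the least $k\ge0$ with $N^k\ge\ell$, and put $K=N^{k+3}\le N^4\ell$. Call $b$ an \textbf{anchor} of $\tau\in T^{\zz^2}$ if the restriction of $\tau$ to $b+[-K,2K)^2$ is the image under $\zeta^{k+3}$ of a valid $3\times3$ array. We call $b+[0,K)^2$ the square of the anchor. We make three observations.

First, the squares of different anchors are disjoint. Indeed, if the squares of $b$ and $b'$ meet, then the square of $b$ lies in $b'+[-K,2K)^2$. Comparing positions there gives $b\equiv b'$ mod $N$. Applying $\zeta^{-1}$ and repeating gives $b\equiv b'$ mod $K$, so $b=b'$.

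Second, if $\tau$ is valid on $[-2K,2K]^2$, then the origin lies in the square of an anchor. This follows by applying $\zeta^{-1}$ to complete blocks $k+3$ times.

Third, there is a constant $\bar f$ such that
\begin{equation}\label{balance}
\sum_{b'\in b+[0,K)^2}f(\sigma_{b'}\tau)=K^2\bar f\quad\text{whenever $b$ is an anchor of $\tau$.}
\end{equation}
To see this, we sum in four stages.
\begin{itemize}
\item The sum of the translates of $f$ over a block of side $N^k$ is a function $f_0$ of a $2\times2$ array of tiles of level $k$, because $\ell\le N^k$.
\item The sum of the translates of $f_0$ over a macro-tile $\zeta(t)$ involves $\zeta(t)$ and the tiles just outside it. By Lemma~\ref{scheme}(i) and (ii), the latter are determined by the colors of $t$. So this sum is a function $f_1(t)$.
\item The sum of $f_1$ over a macro-tile $\zeta(t)$ is a sum, over cells, of functions of the cell vectors. By Lemma~\ref{scheme}(iii) it is a sum $f_2(t)$ of four functions, each depending on one view of $t$.
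\item The sum of $f_2$ over a macro-tile is constant, by Lemma~\ref{views}.
\end{itemize}
This proves (\ref{balance}). Clearly $|\bar f|\le\|f\|_\infty$.

Now let $\nu$ be shift-invariant, and let $E$ be the event that the origin lies in the square of an anchor. By disjointness, invariance and (\ref{balance}), the integral of $f-\bar f$ over $E$ is zero. By the second observation, $\nu(E^c)\le(4K+1)^2\epsilon(\nu)\le25N^8\ell^2\epsilon(\nu)$. Hence
\[
|\nu(f)-\bar f|\le50N^8\ell^2\|f\|_\infty\,\epsilon(\nu).
\]
Every invariant measure on $Y$ has defect density $0$. So there is only one such measure $\nu_0$, and $\nu_0(f)=\bar f$. This proves (A) and (B) with $C_0=50N^8$. Under the hypothesis of (C) we have $\nu(E)>0$, so anchors occur with positive probability. Applying (\ref{balance}) to the indicator function of a pattern gives (C).
\end{proof}

We will use part (B) for functions which are not quite local. Call a function $g$ on a subset of $T^{\zz^2}$ \textbf{$a$-small} if $|g|\le a$, and if $|g(\tau)-g(\tau')|\le a2^{-r}$ whenever $r\ge0$ and $\tau,\tau'$ agree on $[-r,r]^2$. Apart from the bound on $|g|$, this is a Lipschitz condition for the usual ultrametric. So an $a$-small function has an $a$-small extension to $T^{\zz^2}$, obtained by Lipschitz extension followed by truncation.

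\begin{corollary}\label{holder}
There is a constant $C_1$ such that $|\nu(g)-\nu_0(g)|\le C_1a\,\epsilon(\nu)$ for every $a$-small $g$ on $T^{\zz^2}$ and every shift-invariant $\nu$.
\end{corollary}

\begin{proof}
By telescoping, write $g=\sum_{r\ge0}g_r$, where $g_r$ depends only on $[-r,r]^2$ and $|g_r|\le2a2^{-r}$. Apply Theorem~\ref{tilethm}(B) to each term.
\end{proof}

\section{Equilibrium states at low temperature}\label{states}

In this section we prove Theorem~\ref{mainresult}. We fix an admissible interaction and assume throughout that $\beta$ is large. The letter $C$ denotes constants which may depend on $d$, $S$ and $\Phi$, but not on $\beta$.

\subsection*{Order in the fibers}
A \textbf{plaquette} is a set of sites $\{b\}\times(z+\{0,1\}^{d-2})$. It is \textbf{good} for $x$ if all its sites carry one and the same element of $T$, and \textbf{bad} otherwise. Put $\theta=|S|e^{-\beta}$.

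\begin{definition}
A Gibbs measure $\lambda$ is \textbf{tame} if it is invariant and ergodic under the shifts by $\{0\}\times\zz^{d-2}$, and if for every finite set $E$ of plaquettes
\begin{equation}\label{peierls}
\lambda(\text{all plaquettes in $E$ are bad})\le\theta^{|E|}.
\end{equation}
\end{definition}

The idea of transferring chessboard estimates from the torus to all equilibrium states, which we use next, comes from \cite{BK}.

\begin{lemma}\label{tame}
If $\mu$ is an equilibrium state, then almost every ergodic component of $\mu$ for the shifts by $\{0\}\times\zz^{d-2}$ is tame.
\end{lemma}

\begin{proof}
Put $k=d-2$, and let $\PP$ be the Gibbs distribution on the torus $(\zz/L\zz)^d$, with $L$ large and even. Fix $W\subseteq(\zz/L\zz)^2$, and suppose that all plaquettes over $W$ are bad. A bad plaquette contains an edge of energy at least $J$, and each edge of a fiber lies in $2^{k-1}$ plaquettes. So each fiber over $W$ has at least $2^{1-k}L^k$ such edges. Replace all spins over $W$ by one fixed tile. This lowers the energy by at least
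\[
(2^{1-k}J-2k\delta-16)\,|W|L^k\ge|W|L^k,
\]
where the term $16$ accounts for the four edges at each site in directions $1$ and $2$. The replacement is at most $|S|^{|W|L^k}$-to-one, so
\[
\PP(\text{all plaquettes over $W$ are bad})\le\theta^{|W|L^k}.
\]
We regard $\PP$ as a measure on $\Sigma^{(\zz/L\zz)^k}$ with $\Sigma=S^{(\zz/L\zz)^2}$. Proposition~\ref{chess} then shows that $\PP$ satisfies (\ref{peierls}).

Fix $E$ and let $q=\mu(\text{all plaquettes in $E$ are bad})$. Place $m\ge c_EL^d$ disjoint translates of $E$ in the box $[1,L-1]^d$, where $c_E>0$, and let $Z$ be the number of them which are entirely bad. On this box we have $\mu\le e^{C\beta L^{d-1}}\PP$, by the Gibbs property. For $t>0$, Jensen's inequality and (\ref{peierls}) for $\PP$ give
\[
e^{tqm}\le\mu(e^{tZ})\le e^{C\beta L^{d-1}}\big(1+(e^t-1)\theta^{|E|}\big)^m.
\]
Letting $L\to\infty$ and then $t\to0$ gives $q\le\theta^{|E|}$. Thus $\mu$ satisfies (\ref{peierls}).

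Let $\psi$ be the probability that $E$ is entirely bad under the ergodic component of $x$. It is the limit of the ergodic averages of this event. Expand the $r$th power of such an average. All but a vanishing fraction of the terms involve $r$ disjoint translates of $E$, so $\mu(\psi^r)\le\theta^{r|E|}$. As $r$ is arbitrary, $\psi\le\theta^{|E|}$ almost surely.

Finally, limits of ergodic averages of local functions are tail measurable, and conditioning on tail events preserves the Gibbs property. So almost every component is a Gibbs measure.
\end{proof}

A \textbf{cluster} is a set of plaquettes which is connected under the relation of sharing a site. It lies in a single fiber. Its \textbf{shadow} is the smallest box of sites containing it. Let $D(x)$ be the union of the shadows of the finite clusters of bad plaquettes of $x$.

\begin{lemma}\label{perc}
There is $\rho\le Ce^{-\beta/4}$ with the following property. Let $(x,x')$ be any coupling of two measures satisfying (\ref{peierls}). Then almost surely all clusters of bad plaquettes are finite. Moreover, for every $n\ge0$, the probability that a path in $D(x)\cup D(x')$ leads from a given site to distance $n$ is at most $\rho^{n+1}$.
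\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of plaquettes which are bad for $x$ or for $x'$. If $E\subseteq\mathcal B$, then at least half of $E$ is bad for one of the two. So this event has probability at most $(4\theta^{1/2})^{|E|}$. At most $C^m$ clusters of size $m$ contain a given plaquette, and hence all clusters in $\mathcal B$ are almost surely finite.

Suppose that there is a path as in the statement. Then there are distinct maximal clusters $\gamma_1,\dots,\gamma_r$ of $\mathcal B$ such that the first shadow contains the given site, consecutive shadows are within distance $1$, and the last shadow reaches distance $n$. Put $m_j=|\gamma_j|$ and $m=\sum m_j$. The shadow of $\gamma_j$ has diameter at most $m_j$. So $\sum(m_j+1)\ge n+1$, and $m\ge(n+1)/2$.

For a given $m$ there are at most $2^m$ choices of the sizes and $C^{m_j}$ choices of the shape of $\gamma_j$. There are at most $C(m_{j-1}+m_j)^d$ choices of its location relative to $\gamma_{j-1}$, or to the given site when $j=1$ (with $m_0=0$). This gives at most $C^m$ sequences. The probability is therefore at most $\sum_{m\ge(n+1)/2}(C\theta^{1/2})^m$, which proves the lemma.
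\end{proof}

We assume from now on that $\rho\le1/4$.

\begin{lemma}\label{base}
For each tame $\lambda$ there is $\tau\in T^{\zz^2}$, called the \textbf{base} of $\lambda$, such that almost surely $x_{(b,z)}=\tau_b$ for all $(b,z)\notin D(x)$. In particular, $\lambda(x_{(b,z)}\ne\tau_b)\le\rho$.
\end{lemma}

\begin{proof}
Fix a fiber and regard its plaquettes as closed unit cubes in $\mathbb R^{d-2}$. By Lemma~\ref{perc} and ergodicity, the fiber almost surely has sites outside $D(x)$. Take two of them. Since $d-2\ge2$, the complement of a box is connected, so no single maximal cluster of bad cubes separates the two sites. By the Phragm\'en--Brouwer property of Euclidean space, the union of these clusters does not separate them either. So they are joined by a chain of good plaquettes in which consecutive ones share a site, and hence they carry the same tile. This tile is invariant under shifts along the fiber, and so is almost surely constant.
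\end{proof}

Note that the base is not yet known to be valid.

\begin{lemma}\label{decay}
Let $\lambda$ and $\lambda'$ be tame, and let $n\ge1$.

{\rm (i)} If their bases agree on $[-2n,2n]^2$, then their marginals on $B_n$ are within $|B_n|\rho^{n+1}$ of each other.

{\rm (ii)} For every $W\subseteq\zz^d\setminus\{0\}$,
\[
\EE_\lambda\big\|\lambda(x_0\in\cdot\,|x_W)-\lambda(x_0\in\cdot\,|x_{W\cap B_n})\big\|\le\rho^{n+1}.
\]

{\rm (iii)} The measure $\lambda$ is extremal.
\end{lemma}

\begin{proof}
For (i), take independent samples $x$ and $x'$. Every site of $B_{2n}$ at which they differ lies in $D(x)\cup D(x')$. Apply Lemma~\ref{disagree} with $V=B_n$ and $\Lambda=B_{2n-1}$, and then Lemma~\ref{perc}.

The same argument applies with $\lambda'=\lambda$ after conditioning the first sample on its values outside $B_{2n}$. It shows that this conditioning changes the marginal on $B_n$ by at most $|B_n|\rho^{n+1}$ on average. Letting $n\to\infty$ gives (iii).

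For (ii), let $x$ and $x'$ have law $\lambda$, agree on $W\cap B_n$, and be conditionally independent given their values there. Given $(x_W,x'_W)$ they are independent, with laws $\lambda(\cdot\,|x_W)$ and $\lambda(\cdot\,|x'_W)$. These laws are Gibbs on $\Lambda=B_n\setminus W$. A path of disagreements from $0$ to $\Lambda^c$ must leave $B_n$, and it lies in $D(x)\cup D(x')$. Lemmas~\ref{disagree} and \ref{perc} give
\[
\EE\big\|\lambda(x_0\in\cdot\,|x_W)-\lambda(x'_0\in\cdot\,|x'_W)\big\|\le\rho^{n+1}.
\]
Averaging over $x'$ given $x$, and using convexity of the norm, gives (ii).
\end{proof}

\subsection*{The free energy of a base}
Let $\Omega\subseteq T^{\zz^2}$ be the set of bases of tame measures. By Lemma~\ref{decay}(i), each $\tau\in\Omega$ is the base of exactly one tame measure $\lambda_\tau$. The set $\Omega$ is shift-invariant, and $\tau\mapsto\lambda_\tau$ is continuous and equivariant. By Lemma~\ref{tame}, every equilibrium state has the form
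\begin{equation}\label{decomp}
\mu=\int\lambda_\tau\,d\nu(\tau)
\end{equation}
for a shift-invariant $\nu$ carried by $\Omega$. The base is almost surely a tail measurable function of $x$, since $\tau_b$ is the only spin of density more than $1/2$ in the fiber over $b$.

We compute entropy by revealing the sites in a random order, as in \cite{K}. Let $(\xi_v)_{v\in\zz^d}$ be independent uniform times in $[0,1]$, and let $P_v=\{w:\xi_w<\xi_v\}$. For $\tau\in\Omega$ define
\[
F_n(\tau)=\EE_\xi H_{\lambda_\tau}(x_0\,|\,x_{P_0\cap B_n})-\beta\lambda_\tau(e),\qquad F(\tau)=\lim_{n\to\infty}F_n(\tau).
\]
The sequence $F_n$ is nonincreasing. By Lemma~\ref{decay}(ii) and (F1),
\begin{equation}\label{Fn}
0\le F_n-F\le C\rho^{(n+1)/2}.
\end{equation}
For any $\tau\in T^{\zz^2}$, we write $e(\tau)$ for the value of $e$ at the point $(b,z)\mapsto\tau_b$.

\begin{lemma}\label{free}
{\rm (i)} In (\ref{decomp}) we have $p=\nu(F)$.

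{\rm (ii)} The function $g(\tau)=F(\tau)+\beta e(\tau)$ is $\beta^{-1}$-small on $\Omega$.
\end{lemma}

\begin{proof}
The base is a factor of $\mu$ on which $\sigma_{\vec e_3}$ acts trivially, so it has zero entropy. By the Abramov--Rokhlin formula \cite{WZ}, $h(\mu)$ is the limit of $|\Lambda|^{-1}\int H_{\lambda_\tau}(x_\Lambda)\,d\nu(\tau)$ along large cubes $\Lambda$. By the chain rule,
\[
H_{\lambda_\tau}(x_\Lambda)=\sum_{v\in\Lambda}\EE_\xi H_{\lambda_\tau}(x_v\,|\,x_{P_v\cap\Lambda}).
\]
If $v=(b,z)$ and $v+B_n\subseteq\Lambda$, then the term for $v$ lies between the entropy terms of $F(\sigma_b\tau)$ and $F_n(\sigma_b\tau)$. Integrating and using (\ref{Fn}) gives $h(\mu)-\beta\mu(e)=\nu(F)$, which is (i).

Under $\lambda_\tau$, each spin differs from the base with probability at most $\rho$. Hence $|g|\le C\beta\rho^{1/2}$. Suppose that $\tau,\tau'\in\Omega$ agree on $[-r,r]^2$ with $r\ge2$, and put $n=\lfloor r/2\rfloor$. Then $e(\tau)=e(\tau')$. By (\ref{Fn}), Lemma~\ref{decay}(i) and (F2),
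\[
|g(\tau)-g(\tau')|\le C\beta\big(|B_n|\rho^{n+1}\big)^{1/2}.
\]
Since $\rho\le Ce^{-\beta/4}$, these two bounds give (ii) for large $\beta$.
\end{proof}

We fix a $\beta^{-1}$-small extension of $g$ to $T^{\zz^2}$, and extend $F$ by $F=g-\beta e$. The number $\nu_0(F)$ is the value of $p$ that a phase without defects should have. We do not yet know that such a phase exists, because $\Omega$ might contain no tiling. The next lemma builds an approximate one out of finite pieces of tame measures.

\begin{lemma}\label{patch}
There is $L_0$, independent of $\beta$, with the following property. Suppose that $L\ge L_0$, and that every pattern on $[-L,L]^2$ of positive $\nu_0$-measure extends to an element of $\Omega$. Then
\[
p\ge\nu_0(F)-\beta L^{-10}.
\]
\end{lemma}

\begin{proof}
Put $n=\lfloor L^{1/(d+3)}\rfloor$ and $m=n^{d+1}$, so that $(m+3)n\le L$ for large $L$. Fix one extension in $\Omega$ of each pattern in the statement. Sample $\tau$ from $\nu_0$, and independently sample the times $\xi$. By translating the fixed extensions, we obtain for each site $v=(b,z)$ a tame measure $\lambda^v$ whose base agrees with $\tau$ on $b+[-L,L]^2$.

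Call $P'_v=P_v\cap(v+B_n)$ the set of parents of $v$. We generate $x$ by drawing each spin $x_v$, with fresh randomness, from the law
\[
\lambda^v(x_v\in\cdot\,|\,x_{P'_v}).
\]
These laws are defined because Gibbs measures have full support. The probability that a given site begins a chain of $j$ successive parents is at most $|B_n|^j/j!$. So every site almost surely has finitely many ancestors, and $x$ is well defined. Its law $\tilde\mu$ is shift-invariant.

Condition on $(\tau,\xi)$ and apply the chain rule in order of time. Given all earlier spins, $x_v$ has the law displayed above. Since conditioning reduces entropy, we obtain
\begin{equation}\label{psi}
p\ge h(\tilde\mu)-\beta\tilde\mu(e)\ge\EE\psi,\quad\text{where}\quad\psi=H\big(\lambda^0(x_0\in\cdot\,|\,x_{P'_0})\big)-\beta e(x).
\end{equation}
For fixed $(\tau,\xi)$, the function $\psi$ depends only on $x_{B_n}$, and $|\psi|\le C\beta$. If $x_{B_n}$ were distributed according to $\lambda^0$, then the mean of $\psi$ given $\tau$ would be $F_n(\tau')$, where $\tau'$ is the base of $\lambda^0$. By (\ref{Fn}) and the smallness of $g$,
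\begin{equation}\label{ideal}
|F_n(\tau')-F(\tau)|\le C2^{-n}+2^{-L}.
\end{equation}

It remains to compare the actual conditional law of $x_{B_n}$ with $\lambda^0$. Let $U$ consist of $B_n$ and all its ancestors. Outside a set of $\xi$ of probability at most $|B_n|^{m+1}/m!$, we have $U\subseteq B_{(m+1)n}$. Fix such a $\xi$, and fix $\tau$. The law of $x_U$ and the marginal of $\lambda^0$ on $U$ are respectively
\[
\prod_{v\in U}\lambda^v(x_v\,|\,x_{P'_v})\qquad\text{and}\qquad\prod_{v\in U}\lambda^0(x_v\,|\,x_{P_v\cap U}).
\]
Let $v=(b,z)\in U$. Since $U$ contains the parents of $v$, we have $P_v\cap U\cap(v+B_n)=P'_v$. By Lemma~\ref{decay}(ii), replacing $P_v\cap U$ by $P'_v$ changes the factor for $v$ in the second product by at most $\rho^{n+1}$ on $\lambda^0$-average. The bases of $\lambda^0$ and $\lambda^v$ agree on $b+[-2n,2n]^2$. By Lemma~\ref{decay}(i) and (F2), replacing $\lambda^0$ by $\lambda^v$ then changes this factor by at most $2|B_n|\rho^{n+1}$ on average. By (F3), the two laws on $U$ are within $3|B_L||B_n|\rho^{n+1}$ of each other.

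Combining this with (\ref{psi}) and (\ref{ideal}) gives
\[
p\ge\nu_0(F)-C\beta\Big(2^{-n}+|B_L||B_n|4^{-n}+\frac{|B_n|^{m+1}}{m!}\Big).
\]
The expression in parentheses does not involve $\beta$, and it decays faster than every power of $L$.
\end{proof}

We can now prove the four parts of Theorem~\ref{mainresult}.

\begin{proof}[Proof of (A) and (B)]
Let $\mu$ be an equilibrium state, write it as in (\ref{decomp}), and put $\epsilon=\epsilon(\nu)$. We claim that $\epsilon=0$.

Let $e'(\tau)$ be obtained from $e(\tau)$ by omitting the terms which come from mismatches. Then $e'$ depends on a $2\times2$ square, $|e'|\le d\delta$, and $e'=e$ on $Y$. By Theorem~\ref{tilethm}(B) and the choice of $\delta$,
\[
\nu(e)\ge\epsilon+\nu(e')\ge\nu_0(e)+\epsilon-4C_0d\delta\epsilon=\nu_0(e)+\epsilon/2.
\]
By Lemma~\ref{free} and Corollary~\ref{holder}, it follows for large $\beta$ that
\begin{equation}\label{upper}
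p=\nu(g)-\beta\nu(e)\le\nu_0(F)+C_1\epsilon/\beta-\beta\epsilon/2\le\nu_0(F)-\epsilon.
\end{equation}

Extend a $\nu_0$-random tiling so that it is constant on each fiber. Using the resulting measure in the variational principle gives $p\ge-\beta\nu_0(e)\ge\nu_0(F)-1/\beta$. By (\ref{upper}), $\epsilon\le1/\beta$.

Suppose that $\epsilon>0$, and let $L$ be the largest integer with $C_0(2L+1)^2\epsilon<1$. For large $\beta$ we have $L\ge L_0$ and $L\ge\epsilon^{-1/2}/C$. By Theorem~\ref{tilethm}(C), every pattern on $[-L,L]^2$ of positive $\nu_0$-measure has positive $\nu$-measure, and so extends to an element of $\Omega$. Lemma~\ref{patch} and (\ref{upper}) now give
\[
\epsilon\le\beta L^{-10}\le\epsilon^{-1}\cdot C\epsilon^5=C\epsilon^4.
\]
For large $\beta$ this contradicts $0<\epsilon\le1/\beta$. So $\epsilon=0$, as claimed.

Thus $\nu$ is an invariant measure on $Y$, and so $\nu=\nu_0$. By (\ref{decomp}), $\mu=\int\lambda_\tau\,d\nu_0(\tau)$. This determines $\mu$, which proves (A). Lemmas~\ref{base} and \ref{decay}(iii) give the rest of (B).
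\end{proof}

\begin{proof}[Proof of (C) and (D)]
For $\mu$-almost every $x$, the base $\tau(x)$ is a tiling. The map $x\mapsto\vartheta(\tau(x))$ is the factor map required in (C).

Let $\mu'$ be a periodic Gibbs measure. The average of its finitely many translates is a shift-invariant Gibbs measure, and so equals $\mu$. Hence $\mu'\ll\mu$, and the tail measurable function $\vartheta(\tau(x))$ is defined $\mu'$-almost everywhere. The measure $\mu'$ has a period $(b,0)$ with $b\ne0$, and shifting by this period adds $b$ to the function. So the function is not $\mu'$-almost surely constant, and $\mu'$ is not extremal.
\end{proof}

\section{Comparison with existing results}\label{comparison}

Pavlov's theorem \cite{P} obtains uniqueness and the Bernoulli property together from a small entropy deficit. It was already known that a unique measure of maximal entropy can fail to be weakly mixing in the presence of safe symbols, because of a finite period as in the hard-core model. Theorem~\ref{mainsft} shows that passing to a finite index subgroup does not always remove this failure.

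Radin \cite{R} turned aperiodic tiles into lattice models without periodic ground states. Mi\c{e}kisz \cite{M1} showed, for a model based on Robinson's tiles, that the period of any periodic phase must grow without bound as the temperature tends to zero. This leaves open the possibility of a periodic phase at each fixed temperature, which Theorem~\ref{mainresult}(D) excludes for our model.

Van Enter, Mi\c{e}kisz and Zahradn\'{\i}k \cite{EMZ} obtained non-periodic order at positive temperature in dimension three, using rapidly decaying interactions of infinite range. We borrow from them the idea of stabilizing a structure by ferromagnetic couplings in extra directions.

The closest work known to us is that of Taati \cite{T}, who constructed a four-dimensional finite range model with quasicrystalline Gibbs measures at positive temperature. He uses a fault-tolerant simulation of a cellular automaton which generates aperiodic tilings. Such a simulation also preserves the periodic orbits of the automaton, so the method does not exclude periodic phases. Our result determines all equilibrium states. It also holds on a set of interactions with nonempty interior among those which use one symmetric function in the fiber directions.

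Mi\c{e}kisz \cite{M2} identified the control of pattern frequencies by defects, which he called the strict boundary property, as the criterion for stability of non-periodic ground states. He gave an example which is stable under certain two-body perturbations. Theorem~\ref{tilethm}(B) gives such control for all patterns, with a constant which grows polynomially. We need this because thermal fluctuations generate terms of every range. Already in dimension two, Corollary~\ref{holder} shows that $\nu_0$ is the unique invariant measure minimizing $\epsilon(\nu)+\nu(g)$, for every $a$-small $g$ with $a<1/C_1$. The robust tile sets of \cite{DRS} address a different question: they tolerate errors at independent random locations, whereas a Gibbs measure places its errors where they are most profitable.

\section{Optimal dimension}\label{dimension}

Let $d_*$ be the least dimension in which some finite range interaction, with finitely many spins and finite energies, has no periodic extremal Gibbs measure at some positive temperature. In dimension one such an interaction has a unique Gibbs measure. Together with Theorem~\ref{mainresult}, this gives
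\[
2\le d_*\le4.
\]
We have not determined $d_*$. Our construction uses two dimensions for the tiles and two more to order the fibers, and neither number can be reduced within this method. We also do not know whether the odometer in Theorem~\ref{mainsft} can be replaced by an irrational rotation.

\end{document}
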